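\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,mathtools}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}

\title[Critical cocycles of nonzero degree]{Critical cocycles of nonzero degree and the range of the acceleration}
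\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Avila and Krikorian proved that an analytic $\SL(2,\R)$ cocycle of nonzero degree and zero Lyapunov exponent over an irrational rotation is analytically conjugate to rotations, provided that it is premonotonic or $L^2$-conjugate to rotations. Their results leave open whether the additional hypothesis can be dropped or, equivalently, whether every critical cocycle is homotopic to a constant. We show that the answer is negative for every irrational frequency and in every nonzero degree. More precisely, a degree $d$, an acceleration $\kappa$, and a Lyapunov exponent $\ell\ge0$ occur together if and only if $\kappa\ge|d|$. The examples are trigonometric polynomials, and for $\ell=0$ their iterates grow at most cubically.

The proof changes the degree of Herman's cocycle at rational frequencies by a gauge that degenerates on two periodic orbits. A resolvent estimate for a holomorphic family of contractions bounds this gauge independently of the period. For Diophantine frequencies, we deduce a complete description of the complexified Lyapunov exponents in each homotopy class. We also give an explicit family of nonzero degree that obeys an Aubry--Andr\'e formula and passes from conjugacy to rotations to nonuniform hyperbolicity through a critical cocycle.
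\end{abstract}

\maketitle

\section{Introduction}

Write $\T=\R/\Z$. A frequency $\alpha\in\R$ and a loop $A\in C^\omega(\T,\SL(2,\R))$ determine the cocycle $(\alpha,A):(x,v)\mapsto(x+\alpha,A(x)v)$, with iterates and Lyapunov exponent
\[
A_n(x)=A(x+(n-1)\alpha)\cdots A(x),\qquad
L(\alpha,A)=\lim_{n\to\infty}\frac1n\int_\T\log\|A_n(x)\|\,dx.
\]
Let $R_\theta$ be the rotation through the angle $2\pi\theta$. The degree $d=\deg A$ is the integer for which $A$ is homotopic to $x\mapsto R_{dx}$. A \emph{conjugacy}, or \emph{gauge}, $B$ replaces $A(x)$ by $B(x+\alpha)A(x)B(x)^{-1}$. We say that $(\alpha,A)$ is \emph{conjugate to rotations} if some $B:\T\to\SL(2,\R)$ makes it $\SO(2,\R)$-valued.

For irrational $\alpha$, Avila's global theory \cite{Av15} classifies cocycles by the exponents of the complexified loops $A_y(x)=A(x+iy)$. The function $y\mapsto L(\alpha,A_y)$ is even and convex, and its slopes lie in $2\pi\Z$. Its right derivative at $0$, divided by $2\pi$, is the acceleration $\omega(\alpha,A)$. The cocycle is \emph{critical} if
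\[
L(\alpha,A)=0\qquad\text{and}\qquad\omega(\alpha,A)>|\deg A|.
\]
In degree zero this is Avila's definition, and the almost Mathieu operator at the self-dual coupling provides examples. In nonzero degree we use the threshold $|\deg A|$ in order to exclude rotation-valued cocycles, whose acceleration is exactly $|\deg A|$.

When $d\ne0$, a vanishing exponent has been shown to force rigidity under several additional hypotheses. For almost every frequency, Krikorian \cite[Main Theorem~B]{Kr04} conjugated smooth cocycles with bounded iterates to a linear rotation. Avila and Krikorian \cite{AK15} call a cocycle \emph{premonotonic} if some iterate is $C^1$-conjugate to a loop that turns every vector with nonzero angular speed as $x$ increases. For every irrational frequency, they proved that an analytic cocycle with $d\ne0$ is analytically conjugate to rotations if it is premonotonic with zero exponent, or if it is conjugate to rotations by a gauge in $L^2$ \cite[Theorems~1.1 and~1.8]{AK15}. Avila \cite[Remark~13]{Av15} covered the entire zero-exponent locus in nonzero degree by countably many submanifolds of positive codimension, allowing for critical cocycles without exhibiting any. Recently, Xia and Xu \cite{XX26} proved the bound
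\begin{equation}\label{eq:lower}
\omega(\alpha,A)\ge|\deg A|
\end{equation}
and showed that, for $d\ne0$, equality is equivalent to premonotonicity.

Thus an analytic cocycle of nonzero degree with zero exponent is either analytically conjugate to rotations or critical. These results do not decide whether the second case occurs. If it did not, a vanishing exponent alone would imply rigidity in every nontrivial homotopy class. We show that it always occurs, and that \eqref{eq:lower} is the only relation between the three invariants.

\begin{theorem}\label{thm:main}
Let $\alpha\in\R\setminus\mathbb Q$, $d,\kappa\in\Z$, and $\ell\ge0$. There exists $A\in C^\omega(\T,\SL(2,\R))$ with
\[
\deg A=d,\qquad \omega(\alpha,A)=\kappa,\qquad L(\alpha,A)=\ell
\]
if and only if $\kappa\ge|d|$. In that case $A$ can be chosen with Fourier support in $[-\kappa,\kappa]$ and with
\begin{equation}\label{eq:profile}
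L(\alpha,A_y)=\ell+2\pi\kappa|y|\qquad(y\in\R).
\end{equation}
If $\ell=0$ and $\kappa\ge1$, one can also require $\sup_{x\in\T}\|A_n(x)\|\le K(\kappa n)^3$ for all $n\ge1$, where $K$ is an absolute constant.
\end{theorem}

\begin{corollary}\label{cor:rigid}
For every $\alpha\in\R\setminus\mathbb Q$ and $d\ne0$, there is a trigonometric polynomial $A:\T\to\SL(2,\R)$ with $\deg A=d$ and $L(\alpha,A)=0$ such that:
\begin{enumerate}
\item $(\alpha,A)$ is not conjugate to rotations by any gauge in $L^2$;
\item the iterates $A_n$ are not uniformly bounded;
\item no sequence of $C^1$-conjugates of $(\alpha,A)$ converges in $C^1$ to a rotation-valued cocycle.
\end{enumerate}
\end{corollary}

The closest earlier constructions are in the smooth category. For frequencies of bounded type, Wang and You \cite{WY18} made the exponent of certain nonuniformly hyperbolic cocycles vanish by small smooth perturbations, and their construction includes nonzero degree. This cannot happen in the analytic topology, where the exponent is continuous \cite{BJ02,AJS14}. Avila and Krikorian \cite[Section~1.1]{AK15} remarked that even cocycles of nonzero degree that fail to be premonotonic are delicate to construct, and indicated an approach through Young's parameter exclusion \cite{You97}. Theorem~\ref{thm:main} gives such cocycles for every irrational frequency and every value of the exponent. To our knowledge, no analytic critical cocycle of nonzero degree was previously known, for any frequency.

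Under a weak arithmetic condition, the whole function $y\mapsto L(\alpha,A_y)$ can be prescribed. Put $\beta(\alpha)=\limsup_{k\to\infty}-\frac1k\log\dist(k\alpha,\Z)$. This number vanishes for all Diophantine frequencies.

\begin{theorem}\label{thm:profiles}
Let $\alpha\in\R\setminus\mathbb Q$ and $d\in\Z$, and assume that $\beta(\alpha)=0$ or $d=0$. Let $\Lambda:\R\to[0,\infty)$ be even, convex, and piecewise affine, with finitely many slopes, all in $2\pi\Z$. There exists $A\in C^\omega(\T,\SL(2,\R))$ of degree $d$, extending to an entire function, with
\[
L(\alpha,A_y)=\Lambda(y)\qquad(y\in\R)
\]
if and only if $\Lambda'(0^+)\ge2\pi|d|$.
\end{theorem}

Every analytic cocycle has only finitely many slopes on a closed substrip of its domain. On such strips, Theorem~\ref{thm:profiles} therefore lists all the functions that occur.

Our last result shows how a conjugacy to rotations breaks down. For $d\ne0$ and $\mu>0$, define the loop of degree $d$
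\begin{equation}\label{eq:family}
U^\mu(x)=R_{dx/2}\begin{pmatrix}1&4\mu\sin2\pi dx\\0&1\end{pmatrix}R_{dx/2}.
\end{equation}

\begin{theorem}\label{thm:family}
For every $\alpha\in\R\setminus\mathbb Q$ and $y\in\R$,
\begin{equation}\label{eq:AA}
L(\alpha,U^\mu_y)=\max\bigl\{2\pi|d||y|,\ \log\mu+4\pi|d||y|\bigr\}.
\end{equation}
The cocycle $(\alpha,U^\mu)$ is analytically conjugate to rotations for $\mu<1$ and critical for $\mu=1$. For $\mu>1$ it has positive exponent and is not premonotonic.
\end{theorem}

In particular, $L(\alpha,U^\mu)=\max\{0,\log\mu\}$, as in the Aubry--Andr\'e formula for the almost Mathieu operator \cite{BJ02}. Hence the exponent, which is analytic on the premonotonic locus \cite[Theorem~1.3]{AK15}, has points of nondifferentiability in every nontrivial homotopy class of analytic cocycles. Moreover, the set of cocycles analytically conjugate to rotations is not closed in any of these classes. For the corresponding phenomenon in degree zero, see \cite[Section~2]{FK18}.

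\subsection*{Main ideas of the proof}
The change of degree is easiest to see at frequency zero. Let $1\le r\le\kappa$ and $\delta(x)=\sin\pi x\,\sin\pi(x-\frac r{2\kappa})$. Conjugating $R_{\kappa x}$ by $\diag(\delta(x),1)$ gives
\[
\begin{pmatrix}\cos2\pi\kappa x&-\delta(x)\sin2\pi\kappa x\\ \delta(x)^{-1}\sin2\pi\kappa x&\cos2\pi\kappa x\end{pmatrix}.
\]
The gauge is singular, but the new loop is analytic. It turns backwards wherever $\delta<0$, so its degree is $\kappa-r$. Off the real axis the gauge is invertible, so the complexified exponent is unchanged.

No such gauge exists at an irrational frequency, since the zeros of its determinant would form a finite invariant set. We therefore work at a rational frequency $p/q$ and let the gauge degenerate on two periodic orbits, with the unstable direction as its kernel on one and the stable direction on the other. This is a transformation of Darboux--Schlesinger type; compare \cite{Bor04}. The gauge is a polynomial of degree $q$, determined by a linear system of size $2q$. The main difficulty is to bound it as $q\to\infty$.

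We treat the position $t$ of the two orbits as a complex variable. The initial cocycle contracts the projective disk above the real axis, so its invariant directions are given by holomorphic self-maps of the disk. By von Neumann's inequality, the matrix of the system is then $I+W(t)$ with $\|W(t)\|\le1$ for $|t|<1$. At $t=0$ it is triangular with unit diagonal. The Kolmogorov--Smirnov inequality transfers this information to the real orbits, $|t|=1$, with constants independent of $q$. Fractional moments of resolvents are familiar from \cite{AM93}, and a holomorphic operator family is used in \cite[Section~3]{XX26} to obtain boundary estimates that are uniform over representations of the dynamics.

As $p/q\to\alpha$, a subsequence of the new cocycles converges, so the limit has the new degree. The gauges converge only off the real axis, which is enough to determine the exponent and the acceleration.

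\subsection*{Organization of the paper}
Section~\ref{sec:prelim} describes the initial cocycle. Sections~\ref{sec:interp} and~\ref{sec:gauge} construct and estimate the singular gauge, and Section~\ref{sec:limit} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:rigid}. Theorems~\ref{thm:profiles} and~\ref{thm:family} are proved in Sections~\ref{sec:glue} and~\ref{sec:family}.

\section{Rational frequencies and Herman's cocycle}\label{sec:prelim}

We write $z=x+iy$ and $w=e^{2\pi iz}$, so that $y>0$ corresponds to $w\in\D\setminus\{0\}$, where $\D$ is the open unit disk. Holomorphic functions of $z$ are understood to be 1-periodic. The circle $\partial\D$ carries normalized arc length, and $K$ denotes absolute constants that may change from line to line.

We use the following facts about analytic $\SL(2,\C)$ cocycles with irrational frequency~$\alpha$.
\begin{enumerate}
\item[(F1)] The function $y\mapsto L(\alpha,A_y)$ is convex, with slopes in $2\pi\Z$. If it is positive and affine near $y_0$, then $(\alpha,A_{y_0})$ is uniformly hyperbolic, with analytic invariant directions \cite[Theorems~5 and~6]{Av15}.
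\item[(F2)] If real numbers $\alpha_j$ tend to $\alpha$ and $A^{(j)}\to A$ uniformly on a complex neighborhood of $\T$, then $L(\alpha_j,A^{(j)})\to L(\alpha,A)$. See \cite{BJ02} and \cite[Theorem~1.5]{AJS14}.
\end{enumerate}

\subsection{The exponent at a rational frequency}
The following computation underlies Avila's proof of quantization. It will be used in Sections~\ref{sec:glue} and~\ref{sec:family}.

\begin{lemma}\label{lem:trace}
Let $A:\T\to\SL(2,\C)$ have Fourier support in $[-N,N]$, and let $\alpha=p/q$ in lowest terms. Then $\tr A_q(z)=\sum_{|k|\le N}\tau_kw^{kq}$ for some $\tau_k\in\C$, and
\[
L(p/q,A_y)=\max\Bigl\{0,\ \max_{|k|\le N}\bigl(\tfrac1q\log|\tau_k|-2\pi ky\bigr)\Bigr\}+O(1/q),
\]
with an implied constant depending only on $N$.
\end{lemma}
\begin{proof}
Since $A_q(z+\alpha)=A(z)A_q(z)A(z)^{-1}$, the trace has period $1/q$. The number $qL(p/q,A_y)$ is the mean over $x$ of the logarithm of the spectral radius of $A_q(x+iy)$. This logarithm differs from $\log^+|\tr A_q(x+iy)|$ by at most $\log2$. Let $c=\max_k|\tau_k|e^{-2\pi kqy}$. Then $|\tr A_q(x+iy)|\le(2N+1)c$. By Jensen's formula, the mean of $\log|\tr A_q(x+iy)|$ is at least $\log(4^{-N}c)$. These two bounds give the assertion.
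\end{proof}

\subsection{Invariant directions}
Fix an integer $\kappa\ge1$ and a number $\ell\ge0$. Choose $s\ge0$ with $\cosh s=e^\ell$, and put $a=\cosh s$, $b=\sinh s$, and $\rho=b/a\in[0,1)$. Our initial cocycle is a symmetric form of Herman's example \cite{Her83},
\[
H(z)=R_{\kappa z/2}\diag(e^s,e^{-s})R_{\kappa z/2}.
\]
It has degree $\kappa$, and it equals $R_{\kappa z}$ when $\ell=0$. With $\Q=\frac1{\sqrt2}\left(\begin{smallmatrix}1&-i\\1&i\end{smallmatrix}\right)$, we have
\[
G(w):=\Q H(z)\Q^{-1}=\begin{pmatrix}aw^{-\kappa}&b\\b&aw^\kappa\end{pmatrix}.
\]
The value of the exponent in the next lemma is classical; see \cite{Her83,AB02}.

\begin{lemma}\label{lem:sections}
Let $\alpha\in\R$ and $\lambda=e^{2\pi i\alpha}$. There are holomorphic maps $m_u,m_s:\D\to\D$, vanishing at $0$, such that the lines
\[
E^u(w)=\C\,(1,m_u(w))^T,\qquad E^s(w)=\C\,(m_s(w),1)^T
\]
satisfy $G(w)E^{u}(w)=E^{u}(\lambda w)$ and $G(w)E^{s}(w)=E^{s}(\lambda w)$ for $0<|w|<1$. If $\alpha$ is irrational, then $L(\alpha,H_y)=\ell+2\pi\kappa|y|$ for all $y\in\R$.
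\end{lemma}
\begin{proof}
The invariance equations are
\[
m_u(\lambda w)=w^\kappa\,\frac{w^\kappa m_u(w)+\rho}{1+\rho w^\kappa m_u(w)},\qquad
m_s(w)=w^\kappa\,\frac{w^\kappa m_s(\lambda w)-\rho}{1-\rho w^\kappa m_s(\lambda w)}.
\]
Each is the fixed point equation of a self-map of the set of holomorphic functions with $|m(w)|\le|w|$. If two such functions agree to order $j$ at $0$, their images agree to order $j+2\kappa$. Along the iterates of $m=0$, each Taylor coefficient is therefore eventually constant. Being bounded, these iterates converge locally uniformly to a solution.

Since $|m_um_s|<1$, the two lines are transverse, and they diagonalize the cocycle on every circle $|w|=e^{-2\pi y}<1$. The multiplier on $E^u$ is $aw^{-\kappa}(1+\rho w^\kappa m_u(w))$, and the logarithm of its modulus has mean $\ell+2\pi\kappa y$. The corresponding mean on $E^s$ is the opposite number, because $\det G=1$. Birkhoff's theorem gives the formula for $y>0$. Evenness and continuity give it for all $y$.
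\end{proof}

From here to the end of Section~\ref{sec:gauge}, we assume that
\begin{equation}\label{eq:standing}
\alpha=p/q,\qquad q>\max\{2,\kappa\}\text{ is prime},\qquad q\nmid p,\qquad q\ell\ge1.
\end{equation}
Set
\[
\Gamma=\{t\in\partial\D:\ a^q\,|\Re t^\kappa|>1\}.
\]
Since $a^q\ge e>\sqrt2$, this open set has measure at least $1/2$.

\begin{lemma}\label{lem:gaps}
We have $\tr H_q(x)=2a^q\cos2\pi\kappa qx$. If $w_0^q\in\Gamma$, then $m_u$ and $m_s$ extend holomorphically to a neighborhood of $w_0$, and $|m_u(w_0)|=|m_s(w_0)|=1$.
\end{lemma}
\begin{proof}
Let $G_q(w)=G(\lambda^{q-1}w)\cdots G(w)$. Its trace is a Laurent polynomial in $\zeta=w^\kappa$ with exponents in $[-q,q]$. It is invariant under multiplication of $\zeta$ by the primitive $q$th root of unity $\lambda^\kappa$, so only the exponents $0$ and $\pm q$ occur. The coefficients of $\zeta^{\pm q}$ are $a^q\lambda^{\pm\kappa q(q-1)/2}=a^q$. Replacing $\zeta$ by $-\zeta$ turns $G$ into the conjugate of $-G$ by $\diag(1,-1)$. As $q$ is odd, the trace is odd in $\zeta$, and the constant term vanishes.

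If $w_0=e^{2\pi ix_0}$ and $w_0^q\in\Gamma$, then $H_q(x_0)$ is a real hyperbolic matrix. The two eigenlines of $G_q(w)$ are thus holomorphic near $w_0$. At $w_0$ they are the images under $\Q$ of real lines, so each is spanned by a vector whose coordinates have equal modulus. For $|w|<1$, the lines $E^u(w)$ and $E^s(w)$ are the eigenlines of $G_q(w)$. This gives the required extensions.
\end{proof}

\section{Interpolation with bounds independent of the period}\label{sec:interp}

\subsection{Fractional moments of a resolvent}
Inner products are linear in the second variable.

\begin{lemma}\label{lem:resolvent}
Let $W(t)$, $t\in\D$, be a holomorphic family of $n\times n$ matrices such that $\|W(t)\|\le1$ and $W(0)$ is strictly lower triangular. Then $I+W(t)$ is invertible, and the entries of $Y(t)=(I+W(t))^{-1}$ satisfy
\[
\int_0^1|Y_{jk}(\varrho e^{2\pi i\theta})|^{3/4}\,d\theta\le11\qquad(0\le\varrho<1).
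\]
\end{lemma}
\begin{proof}
Suppose that $W(t_0)v=-v$ for a unit vector $v$. The maximum principle gives $\langle v,W(t)v\rangle=-1$ for all $t$. Hence $W(0)v=-v$, which is impossible because $W(0)$ is nilpotent. Thus $Y$ is holomorphic on $\D$. Since $I+W(t)$ has nonnegative real part, so does $Y(t)$.

The matrix $Y(0)$ is triangular with unit diagonal. The $2\times2$ principal minors of its real part are nonnegative, so $|Y_{jk}(0)|\le2$. For $\eps\in\{\pm1,\pm i\}$, put
\[
f_\eps(t)=\tfrac14\bigl\langle e_j+\eps e_k,\,Y(t)(e_j+\eps e_k)\bigr\rangle.
\]
Then $\Re f_\eps\ge0$, $|f_\eps(0)|\le1$, and $Y_{jk}=\sum_\eps\bar\eps f_\eps$.

We now use the argument of Kolmogorov and Smirnov; see \cite[Chapter~3]{Dur70}. Unless it vanishes identically, $f_\eps$ has no zeros, and its principal power $f_\eps^{3/4}$ has argument in $[-3\pi/8,3\pi/8]$. By the mean value property,
\[
\cos\frac{3\pi}8\int_0^1|f_\eps(\varrho e^{2\pi i\theta})|^{3/4}\,d\theta\le\Re\bigl(f_\eps(0)^{3/4}\bigr)\le1.
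\]
Finally, $|Y_{jk}|^{3/4}\le\sum_\eps|f_\eps|^{3/4}$ and $4/\cos(3\pi/8)<11$.
\end{proof}

\subsection{The interpolating polynomial}
Fix an integer $r$ with $1\le r\le\kappa$, and put $\sigma=e^{\pi ir/\kappa}$. Then $\sigma\ne1$ and $\sigma\Gamma=\Gamma$. For $t\in\Gamma$, consider the following conditions on a $2\times2$ matrix polynomial $B$:
\begin{equation}\label{eq:kernels}
B(w)E^u(w)=0\quad\text{if }w^q=t,\qquad
B(w)E^s(w)=0\quad\text{if }w^q=\sigma t.
\end{equation}
We call these $2q$ distinct points the \emph{nodes}. The lines in \eqref{eq:kernels} are defined there by Lemma~\ref{lem:gaps}.

\begin{proposition}\label{prop:interp}
There exist $t\in\Gamma$ and a solution $B(w)=\sum_{j=0}^qB_jw^{q-j}$ of \eqref{eq:kernels} with $B_0=I$ and
\begin{equation}\label{eq:coeff}
\|B_q\|+\sum_{j=0}^q(1+j)^{-3/2}\|B_j\|\le K.
\end{equation}
For this $t$, every solution of degree at most $q$ equals $\Theta B$, where $\Theta$ is its coefficient of~$w^q$.
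\end{proposition}
\begin{proof}
Let $\PP$ be the space of scalar polynomials of degree less than $q$, with the monomials as an orthonormal basis. Let $Z_t$ be multiplication by $w$ modulo $w^q-t$. Thus $Z_tw^j=w^{j+1}$ for $j<q-1$, and $Z_tw^{q-1}=t$. For $t\in\D$, this operator is a contraction with $Z_t^q=tI$, so its spectrum lies in $\D$. The operator
\[
W(t)=\begin{pmatrix}0&m_u(Z_t)\\m_s(Z_{\sigma t})&0\end{pmatrix}\qquad\text{on }\PP\oplus\PP
\]
is therefore defined and holomorphic in $t\in\D$. By von Neumann's inequality \cite{vN51}, a holomorphic function bounded by $1$ on $\D$ sends such a contraction to a contraction. Hence $\|W(t)\|\le1$. Because $m_u(0)=m_s(0)=0$, the matrix of $W(0)$ is strictly lower triangular when the basis is ordered by degree. Lemma~\ref{lem:resolvent} applies.

For $t\ne0$ and $f\in\PP$, the polynomial $m_u(Z_t)f$ is the Lagrange interpolant of $m_uf$ at the $q$th roots of $t$, and likewise for $m_s$. By this description and Lemma~\ref{lem:gaps}, $W$ extends holomorphically across $\Gamma$. The function $\det(I+W)$ has no zeros in $\D$, so its zeros on $\Gamma$ are isolated. Let $\Gamma'$ be their complement in $\Gamma$. By Fatou's lemma, each entry of $Y=(I+W)^{-1}$ satisfies
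\begin{equation}\label{eq:moment}
\int_{\Gamma'}|Y_{jk}|^{3/4}\le11.
\end{equation}

Let $t\in\Gamma'$. Write a row of a matrix polynomial of degree at most $q$ as $(\xi_0w^q+\xi,\ \eta_0w^q+\eta)$, with $\xi_0,\eta_0\in\C$ and $\xi,\eta\in\PP$. Regarding constants as elements of $\PP$, we can express \eqref{eq:kernels} for this row as
\[
(t\xi_0+\xi)+m_u(Z_t)(t\eta_0+\eta)=0,\qquad
m_s(Z_{\sigma t})(\sigma t\xi_0+\xi)+(\sigma t\eta_0+\eta)=0.
\]
Equivalently,
\begin{equation}\label{eq:system}
(I+W(t))\begin{pmatrix}\xi+\sigma t\xi_0\\ \eta+t\eta_0\end{pmatrix}
=(\sigma-1)t\begin{pmatrix}\xi_0\\-\eta_0\end{pmatrix}.
\end{equation}
Each pair $(\xi_0,\eta_0)$ thus determines exactly one admissible row. This proves that the monic solution $B$ exists, and it proves the last assertion.

For the two rows of $B$, the right side of \eqref{eq:system} is a single basis vector times a number of modulus at most $2$. Every entry of every $B_j$ is consequently bounded by $1+2|Y_{kl}(t)|$, for indices $k,l$ that do not depend on $t$. By \eqref{eq:moment}, $\int_{\Gamma'}\|B_j\|^{3/4}\le K$ for all $j$. Hence
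\[
\int_{\Gamma'}\Bigl(\|B_q\|^{3/4}+\sum_{j=0}^q(1+j)^{-9/8}\|B_j\|^{3/4}\Bigr)\le K.
\]
Since $\Gamma'$ has measure at least $1/2$, the integrand is bounded by an absolute constant at some $t\in\Gamma'$. The inequality $\sum c_j\le(\sum c_j^{3/4})^{4/3}$ for $c_j\ge0$ now gives \eqref{eq:coeff}.
\end{proof}

\section{Singular gauges and the change of degree}\label{sec:gauge}

We first express the degree of a loop through the zeros of its trace. If $M\in\SL(2,\R)$ has zero trace, it has no real eigenvector, so the quadratic form $v\mapsto\det(v,Mv)$ is definite. Let $\epsilon(M)$ be its sign. Then
\begin{equation}\label{eq:sign}
\epsilon(M)=\sgn(M_{21}-M_{12}),\qquad
\epsilon(DMD^{-1})=\sgn(\det D)\,\epsilon(M)
\end{equation}
for every invertible real matrix $D$.

\begin{lemma}\label{lem:degree}
If $M\in C^1(\T,\SL(2,\R))$ and all zeros of $\tr M$ are simple, then
\[
\deg M=-\frac12\sum_{\tr M(x)=0}\sgn\bigl(\tr M'(x)\bigr)\,\epsilon(M(x)).
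\]
\end{lemma}
\begin{proof}
The function $g(M)=\tr M+i(M_{21}-M_{12})$ satisfies $|g(M)|^2=2+\sum M_{jk}^2$ on $\SL(2,\R)$, and $g(R_\theta)=2e^{2\pi i\theta}$. Hence $\deg M$ is the winding number of $g\circ M$. This is half the signed number of crossings of the imaginary axis, which is the stated sum.
\end{proof}

\begin{proposition}\label{prop:rational}
Assume \eqref{eq:standing}, and let $d\in\Z$ satisfy $|d|<\kappa$. There exist a loop $A:\T\to\SL(2,\R)$ of degree $d$, with Fourier support in $[-\kappa,\kappa]$, and a holomorphic matrix function $\Phi$ on $y<0$ such that
\begin{gather}
A(z)=\Phi(z+\alpha)H(z)\Phi(z)^{-1},\qquad
\|\Phi(z)\|\le K\bigl(1+|y|^{-3/2}\bigr),\label{eq:conj}\\
\det\Phi(z)=\gamma\,(1-tw^{-q})(1-\sigma tw^{-q}),\label{eq:det}
\end{gather}
where $\gamma,t,\sigma$ are constants with $|\gamma|\ge1$ and $|t|=|\sigma|=1$.
\end{proposition}
\begin{proof}
Take $r=\kappa-|d|$, and let $t$ and $B$ be given by Proposition~\ref{prop:interp}.

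\medskip
\noindent{\it Step 1. Cancel the poles.}
The polynomial $\det B$ is monic of degree $2q$ and vanishes at the nodes. Thus
\begin{equation}\label{eq:detB}
\det B(w)=(w^q-t)(w^q-\sigma t).
\end{equation}
Define the rational function
\[
\widetilde G(w)=B(\lambda w)G(w)B(w)^{-1}.
\]
Its determinant is $1$, because $\lambda^q=1$. At a node $w_0$, the zero of $\det B$ is simple. So $B(w_0)$ has rank one, its kernel is the line prescribed in \eqref{eq:kernels}, and this line contains the image of $\adj B(w_0)$. The invariance in Lemma~\ref{lem:sections} extends to the nodes by continuity, so $G(w_0)$ maps this line to $\ker B(\lambda w_0)$. Therefore
\[
B(\lambda w_0)G(w_0)\adj B(w_0)=0,
\]
and $\widetilde G$ has no pole at $w_0$. Since $B$ is monic and $B(0)$ is invertible, $\widetilde G$ has poles of order at most $\kappa$ at $\infty$ and at $0$. It is thus a Laurent polynomial with exponents in $[-\kappa,\kappa]$.

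\medskip
\noindent{\it Step 2. Make the cocycle real.}
Let $X=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. On matrix polynomials of degree at most $q$, define the involution
\[
P^\#(w)=w^q\,\overline{P(1/\bar w)}\,X,
\]
where the bar denotes entrywise conjugation. By Lemma~\ref{lem:gaps}, each line $E$ in \eqref{eq:kernels} satisfies $XE=\overline E$. Hence $B^\#$ also solves \eqref{eq:kernels}, and Proposition~\ref{prop:interp} gives
\[
B^\#=\Theta B,\qquad \Theta=\overline{B_q}X.
\]
Applying the involution again yields $\overline\Theta\Theta=I$.

For $|c|=1$, put $C=cI+\bar c\Theta$. Then $\overline C\Theta=C$, so $(CB)^\#=CB$. The function
\[
\bar c^{\,2}\det C=1+\bar c^{\,2}\tr\Theta+\bar c^{\,4}\det\Theta
\]
has mean $1$ on the unit circle. We may therefore choose $c$ with $|\det C|\ge1$. By \eqref{eq:coeff}, we also have $\|C\|\le K$. Set
\[
A(z)=C\widetilde G(w)C^{-1},\qquad
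\Phi(z)=w^{-q}CB(w)\Q,\qquad
D(x)=e^{-\pi iqx}CB(e^{2\pi ix})\Q.
\]
The identities $(CB)^\#=CB$ and $\overline\Q=X\Q$ show that $D(x)$ is real for $x\in\R$. Away from the nodes,
\begin{equation}\label{eq:realconj}
A(x)=(-1)^pD(x+\alpha)H(x)D(x)^{-1},\qquad
A_q(x)=D(x)H_q(x)D(x)^{-1}.
\end{equation}
By continuity, $A$ maps $\T$ into $\SL(2,\R)$. The identity in \eqref{eq:conj} holds by construction, and \eqref{eq:detB} gives \eqref{eq:det} with $\gamma=\det(C\Q)$. For $y<0$, the bound \eqref{eq:coeff} gives
\[
\|\Phi(z)\|\le K\sup_{j\ge0}(1+j)^{3/2}e^{-2\pi j|y|}\le K\bigl(1+|y|^{-3/2}\bigr).
\]

\medskip
\noindent{\it Step 3. Compute the degree.}
By Lemma~\ref{lem:gaps} and \eqref{eq:realconj}, both $H_q$ and $A_q$ have trace $2a^q\cos2\pi\kappa qx$. Its zero set $\mathcal Z\subset\T$ consists of $2\kappa q$ equally spaced simple zeros. None of them is a node, since $t,\sigma t\in\Gamma$. As $\deg H_q=\kappa q$, every zero contributes $+1/2$ to the formula of Lemma~\ref{lem:degree} for $H_q$. Equations \eqref{eq:sign} and \eqref{eq:realconj} then give
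\[
q\deg A=\deg A_q=\frac12\sum_{x\in\mathcal Z}\sgn\det D(x).
\]
Write $t=e^{2\pi iqx_0}$. By \eqref{eq:detB}, $\det D(x)$ is a nonzero real multiple of
\[
\sin\pi q(x-x_0)\,\sin\pi q\Bigl(x-x_0-\frac r{2\kappa q}\Bigr).
\]
In each period of length $1/q$, this function has one sign at $r$ points of $\mathcal Z$ and the opposite sign at the other $2\kappa-r$. Hence $\deg A=\pm(\kappa-r)=\pm d$. If the sign is wrong, replace $C$ by $\diag(1,-1)C$. This reverses the degree and preserves all the other conclusions.
\end{proof}

\section{Passage to irrational frequencies}\label{sec:limit}

The limiting cocycle has a different degree from $H$, but remains conjugate to $H$ off the real axis.

\begin{proposition}\label{prop:limit}
Let $\alpha\in\R\setminus\mathbb Q$ and $\ell\ge0$, and let $d,\kappa$ be integers with $|d|<\kappa$. There exist a loop $A:\T\to\SL(2,\R)$ of degree $d$, with Fourier support in $[-\kappa,\kappa]$, and a holomorphic map $\Phi:\{y<0\}\to\SL(2,\C)$ satisfying \eqref{eq:conj}.
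\end{proposition}
\begin{proof}
Choose primes $q_j\to\infty$ and integers $p_j$ with $p_j/q_j\to\alpha$, and put $\ell_j=\ell+1/q_j$. Then \eqref{eq:standing} holds for all large $j$. Let $H^{(j)}$ be the loop associated with $\ell_j$, and let $A^{(j)},\Phi^{(j)}$ be given by Proposition~\ref{prop:rational}. Note that $H^{(j)}\to H$ locally uniformly.

By \eqref{eq:conj} and Montel's theorem, a subsequence of $\Phi^{(j)}$ converges locally uniformly on $y<0$ to a function $\Phi$ that obeys the same bound. By \eqref{eq:det}, $\det\Phi$ is a constant of modulus at least $1$. Along this subsequence, $A^{(j)}$ converges uniformly on the line $y=-1$ to $\Phi(z+\alpha)H(z)\Phi(z)^{-1}$. Hence the $2\kappa+1$ Fourier coefficients of $A^{(j)}$ converge, and $A^{(j)}$ tends to a trigonometric polynomial $A$, locally uniformly on $\C$.

The limit maps $\T$ into $\SL(2,\R)$, has degree $d$, and satisfies \eqref{eq:conj}. Dividing $\Phi$ by a square root of its determinant completes the proof.
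\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The condition $\kappa\ge|d|$ is necessary by \eqref{eq:lower}, which is \cite[Proposition~2.2]{XX26}. If $\kappa=d=0$, take $A=\diag(e^\ell,e^{-\ell})$. If $\kappa=|d|\ge1$, take $H$ or its conjugate by $\diag(1,-1)$, and use Lemma~\ref{lem:sections}. These loops are rotation-valued when $\ell=0$.

If $\kappa>|d|$, take $A$ from Proposition~\ref{prop:limit}. For $y<0$, the conjugacy gives
\[
L(\alpha,A_y)=L(\alpha,H_y)=\ell+2\pi\kappa|y|.
\]
The left side is even and convex on $\R$, and hence continuous. This proves \eqref{eq:profile}, and therefore $L(\alpha,A)=\ell$ and $\omega(\alpha,A)=\kappa$.

Suppose finally that $\ell=0$, so that $\|H_n(z)\|=e^{2\pi\kappa n|y|}$. We have $A_n(z)=\Phi(z+n\alpha)H_n(z)\Phi(z)^{-1}$ and $\|\Phi^{-1}\|=\|\Phi\|$. Thus \eqref{eq:conj} gives $\|A_n\|\le K(\kappa n)^3$ on the line $y=-1/(\kappa n)$. Since $A$ is real on $\T$, the same bound holds on $y=1/(\kappa n)$. The maximum principle gives it on $\T$.
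\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
Apply Theorem~\ref{thm:main} with $\ell=0$ and any $\kappa>|d|$. Analytic premonotonic cocycles have acceleration $|d|$ \cite[Theorem~1.2]{XX26}, so $(\alpha,A)$ is not premonotonic. The premonotonic class is $C^1$-open, is invariant under $C^1$ conjugacy, and contains every $C^1$ rotation-valued cocycle of nonzero degree \cite[Section~1.1]{AK15}. This proves~(3), and shows that $(\alpha,A)$ is not analytically conjugate to rotations. In nonzero degree, an $L^2$-conjugacy to rotations implies an analytic one \cite[Theorem~1.8]{AK15}, so (1) follows.

If the $A_n$ were uniformly bounded, the averages $\frac1N\sum_{n=1}^NA_n^TA_n$ would have a weak-$*$ limit point $\Sigma$ in $L^\infty$. It would be uniformly positive definite and satisfy $A(x)^T\Sigma(x+\alpha)A(x)=\Sigma(x)$. The bounded gauge $(\det\Sigma)^{-1/4}\Sigma^{1/2}$ would then conjugate $A$ to rotations, contrary to~(1).
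\end{proof}

\section{Gluing and prescribed complexified exponents}\label{sec:glue}

To prove Theorem~\ref{thm:profiles}, we first realize $\Lambda$ in degree zero. We then replace the resulting cocycle near the real axis by one from Theorem~\ref{thm:main}.

\subsection{The degree-zero case}

\begin{lemma}\label{lem:schrodinger}
Let $\alpha\in\R\setminus\mathbb Q$, and let $\Lambda$ be as in Theorem~\ref{thm:profiles}. There is a real trigonometric polynomial $v$ such that $S^v=\left(\begin{smallmatrix}v&-1\\1&0\end{smallmatrix}\right)$ satisfies $L(\alpha,S^v_y)=\Lambda(y)$ for all $y\in\R$.
\end{lemma}
\begin{proof}
Write $\Lambda(y)=\max_{k\in\mathcal I}(c_k+2\pi k|y|)$, with $\mathcal I\subset\{0,\dots,N\}$. Let $V$ be the space of real trigonometric polynomials with Fourier support in $[-N,N]$. At a reduced frequency $p/q$ with $q$ odd, Lemma~\ref{lem:trace} defines a polynomial map $T:V\to V$ by
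\[
\tr S^v_q(x)=T(v)(qx).
\]
Its top homogeneous part $T_0$ is given by $T_0(v)(qx)=\prod_{j=0}^{q-1}v(x+j/q)$. The map $T_0$ is odd and vanishes only at $v=0$. By Borsuk's theorem \cite[Section~4]{Dei85}, its Brouwer degree on any ball about $0$ is odd. For each $f\in V$, the linear homotopy from $T_0$ to $T-f$ has no zeros on a sufficiently large sphere. Hence $T$ is surjective.

Let $p/q\to\alpha$ through such fractions, and choose $v_q$ with $T(v_q)(x)=\sum_{k\in\mathcal I}e^{qc_k}\cos2\pi kx$. Since $\Lambda\ge0$, Lemma~\ref{lem:trace} gives
\begin{equation}\label{eq:approx}
L(p/q,S^{v_q}_y)=\Lambda(y)+O(1/q).
\end{equation}
We claim that $v_q$ is bounded in $V$. Otherwise, along a subsequence, $\|v_q\|\to\infty$ and $v_q/\|v_q\|\to u\ne0$. Choose a height $y$ at which $u$ has no zeros. Then $\nu_q=\min_x|v_q(x+iy)|\to\infty$. Once $\nu_q\ge2$, the matrices $S^{v_q}_y$ preserve the cone $\{|\xi_1|\ge|\xi_2|\}$ and multiply $|\xi_1|$ by at least $\nu_q-1$ there. Thus $L(p/q,S^{v_q}_y)\to\infty$, contradicting \eqref{eq:approx}.

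By (F2) and \eqref{eq:approx}, any limit point $v$ of $v_q$ has the required property.
\end{proof}

\subsection{Replacement near the real axis}

We need a standard type of loop factorization.

\begin{lemma}\label{lem:factor}
Let $y_0>0$, and let $\Psi$ be a smooth 1-periodic map from the line $y=y_0$ to $\SL(2,\C)$. Then $\Psi=P_1P_2$ on this line, where $P_1$ and $P_2$ are continuous 1-periodic $\SL(2,\C)$-valued maps on $y\ge y_0$ and on $|y|\le y_0$, respectively. Both are holomorphic in the interior of their domains, and $P_2$ is real on $\T$.
\end{lemma}
\begin{proof}
We use the Banach algebra norm $\sum_j\|f_j\|e^{-2\pi jy_0}$ on matrix series $f=\sum_jf_jw^j$. A traceless $f$ splits as $f=f^++f^0$, where
\[
f^0=\sum_{j<0}\bigl(f_jw^j+\overline{f_j}\,w^{-j}\bigr)
\]
and $f^+$ contains only nonnegative powers of $w$. Both projections are real linear and bounded. The function $f^+$ extends to $y\ge y_0$, while $f^0$ extends to $|y|\le y_0$ and is real on $\T$. The derivative at $0$ of the map $f\mapsto\log(e^{f^+}e^{f^0})$ is the identity. By the inverse function theorem, the lemma holds when $\Psi$ is close to $I$ in this norm.

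Since $\SL(2,\C)$ is connected and simply connected, a general $\Psi$ is smoothly homotopic to $I$. It is therefore a finite product of exponentials of smooth traceless loops. Approximating these loops by trigonometric polynomials gives an entire $\SL(2,\C)$-valued map $E$ for which $E^{-1}\Psi$ is close to $I$. Factor $E^{-1}\Psi$ and absorb $E$ into $P_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profiles}]
Necessity is \eqref{eq:lower}. Let $S=S^v$ be given by Lemma~\ref{lem:schrodinger}. It has degree zero, which settles the case $d=0$. Assume now that $d\ne0$ and $\beta(\alpha)=0$. Put $\ell=\Lambda(0)$ and $\kappa=\Lambda'(0^+)/2\pi\ge|d|$. Let $F$ be a loop of degree $d$ satisfying \eqref{eq:profile}, and choose $y_0>0$ such that $\Lambda$ is affine on $[0,2y_0]$.

By (F1), both $S$ and $F$ are uniformly hyperbolic at height $y_0$. Their invariant line bundles are analytic, and they are trivial because the base is a circle. Near the line $y=y_0$, each cocycle is thus conjugate to some $\diag(g,g^{-1})$ by a holomorphic $\SL(2,\C)$-valued gauge, where
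\[
\int_\T\log|g(x+iy)|\,dx=\ell+2\pi\kappa y.
\]
It follows that $g=cw^{-\kappa}e^{\varphi}$, where $|c|=e^\ell$ and $\varphi$ is holomorphic with zero mean. Since $\beta(\alpha)=0$, Fourier series give a holomorphic solution of
\begin{equation}\label{eq:cohom}
\varphi(z)=\psi(z+\alpha)-\psi(z)
\end{equation}
near $y=y_0$. A further diagonal conjugacy therefore removes $\varphi$. As $\kappa\ge1$, replacing $F$ by a real translate makes the constants $c$ for $S$ and $F$ agree. We obtain $S(z)=\Psi(z+\alpha)F(z)\Psi(z)^{-1}$ near $y=y_0$, with $\Psi$ holomorphic and $\SL(2,\C)$-valued.

Factor $\Psi=P_1P_2$ by Lemma~\ref{lem:factor}, and define
\[
A(z)=\begin{cases}
P_2(z+\alpha)F(z)P_2(z)^{-1},&|y|\le y_0,\\
P_1(z+\alpha)^{-1}S(z)P_1(z),&y\ge y_0.
\end{cases}
\]
The two expressions agree on $y=y_0$, so $A$ is holomorphic across this line by Morera's theorem. It is real on $\T$, and hence extends to an entire function by reflection. Its degree is $\deg F=d$. The two conjugacies give $L(\alpha,A_y)=\Lambda(y)$ for $y\ge0$, and evenness gives the rest.
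\end{proof}

\begin{remark}
The arithmetic hypothesis is used only to solve \eqref{eq:cohom}. We do not know whether it can be removed from Theorem~\ref{thm:profiles} in every degree. Theorems~\ref{thm:main} and~\ref{thm:family} do not need it.
\end{remark}

\section{An explicit transition in nonzero degree}\label{sec:family}

For the family \eqref{eq:family}, a reversing symmetry determines the trace at every rational frequency with odd denominator. The resulting identity plays the role of Chambers' formula \cite{Ch65} for the almost Mathieu operator.

\begin{lemma}\label{lem:chambers}
Let $d=1$, and let $\alpha=p/q$ in lowest terms with $q$ odd. Then
\[
\tr U^\mu_q(x)=2\cos2\pi qx+4\mu^q\sin^22\pi qx.
\]
\end{lemma}
\begin{proof}
Write $U=U^\mu$ and $q=2n+1$. The loop $U$ has Fourier support in $[-2,2]$ and satisfies
\[
U(-x)=U(x)^{-1},\qquad U(0)=I,\qquad U(\tfrac12)=-I.
\]
Consider the centered product $M(x)=U(x+n\alpha)\cdots U(x-n\alpha)$. By Lemma~\ref{lem:trace}, it has the same trace as $U_q(x)$. The symmetry gives $M(-x)=M(x)^{-1}$, so this trace is even:
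\[
\tr M(x)=c_0+c_1\cos2\pi qx+c_2\cos4\pi qx.
\]
At $x=0$ and $x=\frac12$, the middle factor of $M$ is scalar and the others cancel in pairs. Thus $M(0)=I$ and $M(\frac12)=-I$. Since $q$ is odd, this forces $c_1=2$ and $c_0=-c_2$.

It remains to find $c_2$. We have $R_{x/2}=e^{\pi ix}\Pi+e^{-\pi ix}\overline\Pi$, where $\Pi=\frac12\left(\begin{smallmatrix}1&i\\-i&1\end{smallmatrix}\right)$ is a projection of rank one. The coefficient of $w^2$ in $U$ is therefore
\[
\frac{4\mu}{2i}\,\Pi\begin{pmatrix}0&1\\0&0\end{pmatrix}\Pi=-\mu\Pi.
\]
The shifts in $M$ sum to zero, so its coefficient of $w^{2q}$ is $-\mu^q\Pi$. Hence $c_2=-2\mu^q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Let $d=1$. By Lemmas~\ref{lem:trace} and~\ref{lem:chambers}, for reduced fractions $p/q$ with $q$ odd,
\[
L(p/q,U^\mu_y)=\max\{2\pi|y|,\ \log\mu+4\pi|y|\}+O(1/q).
\]
Letting $p/q\to\alpha$ and using (F2) proves \eqref{eq:AA}. The general case follows because the exponent of $A(d\,\cdot)$ at frequency $\alpha$ and height $y$ equals that of $A$ at frequency $d\alpha$ and height $dy$.

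For $\mu<1$, formula \eqref{eq:AA} gives exponent $0$ and acceleration $|d|$. In nonzero degree, these two conditions imply analytic conjugacy to rotations \cite[Proposition~2.5]{XX26}. For $\mu\ge1$, the exponent is $\log\mu$ and the acceleration is $2|d|$. The cocycle is then not premonotonic, and it is critical exactly when $\mu=1$.
\end{proof}

\begin{thebibliography}{AJS14}

\bibitem[AM93]{AM93}
M.~Aizenman and S.~Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. \textbf{157} (1993), 245--278.

\bibitem[Av15]{Av15}
A.~Avila, \emph{Global theory of one-frequency Schr\"odinger operators}, Acta Math. \textbf{215} (2015), 1--54.

\bibitem[AB02]{AB02}
A.~Avila and J.~Bochi, \emph{A formula with some applications to the theory of Lyapunov exponents}, Israel J. Math. \textbf{131} (2002), 125--137.

\bibitem[AJS14]{AJS14}
A.~Avila, S.~Jitomirskaya, and C.~Sadel, \emph{Complex one-frequency cocycles}, J. Eur. Math. Soc. \textbf{16} (2014), 1915--1935.

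\bibitem[AK15]{AK15}
A.~Avila and R.~Krikorian, \emph{Monotonic cocycles}, Invent. Math. \textbf{202} (2015), 271--331. Numbering as in arXiv:1310.0703.

\bibitem[Bor04]{Bor04}
A.~Borodin, \emph{Isomonodromy transformations of linear systems of difference equations}, Ann. of Math. (2) \textbf{160} (2004), 1141--1182.

\bibitem[BJ02]{BJ02}
J.~Bourgain and S.~Jitomirskaya, \emph{Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential}, J. Statist. Phys. \textbf{108} (2002), 1203--1218.

\bibitem[Ch65]{Ch65}
W.~G. Chambers, \emph{Linear-network model for magnetic breakdown in two dimensions}, Phys. Rev. \textbf{140} (1965), A135--A143.

\bibitem[Dei85]{Dei85}
K.~Deimling, \emph{Nonlinear Functional Analysis}, Springer, Berlin, 1985.

\bibitem[Dur70]{Dur70}
P.~L. Duren, \emph{Theory of $H^p$ Spaces}, Academic Press, New York, 1970.

\bibitem[FK18]{FK18}
B.~Fayad and R.~Krikorian, \emph{Some questions around quasi-periodic dynamics}, arXiv:1809.10375.

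\bibitem[Her83]{Her83}
M.~R. Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension~2}, Comment. Math. Helv. \textbf{58} (1983), 453--502.

\bibitem[Kr04]{Kr04}
R.~Krikorian, \emph{Reducibility, differentiable rigidity and Lyapunov exponents for quasi-periodic cocycles on $\mathbf T\times SL(2,\mathbf R)$}, arXiv:math/0402333.

\bibitem[vN51]{vN51}
J.~von Neumann, \emph{Eine Spektraltheorie f\"ur allgemeine Operatoren eines unit\"aren Raumes}, Math. Nachr. \textbf{4} (1951), 258--281.

\bibitem[WY18]{WY18}
Y.~Wang and J.~You, \emph{The set of smooth quasi-periodic Schr\"odinger cocycles with positive Lyapunov exponent is not open}, Comm. Math. Phys. \textbf{362} (2018), 801--826; arXiv:1501.05380.

\bibitem[XX26]{XX26}
X.~Xia and J.~Xu, \emph{Minimal acceleration and the topology of premonotonic cocycles}, arXiv:2610.37479.

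\bibitem[You97]{You97}
L.-S. Young, \emph{Lyapunov exponents for some quasi-periodic cocycles}, Ergodic Theory Dynam. Systems \textbf{17} (1997), 483--504.

\end{thebibliography}

\end{document}
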